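\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}
\title{Convex bodies with $O(\sqrt n)$ concurrent normals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The centre of an ellipsoid with distinct axes in $\R^n$ lies on $2n$
normals, and the concurrent normals conjecture predicts a point with at
least that many in every convex body. We show that no lower bound linear
in $n$ holds. In every dimension there is a smooth convex body with at most
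$C\sqrt n$ normals through any point of $\R^n$. We also give an explicit
family, stable under perturbation, with fewer than $2n$ concurrent normals
for every $n\ge46$. The bodies are obtained by splitting cone-like singular
points in a family of parallel fronts.
\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset\R^n$ be a convex body with smooth boundary. The hypersurfaces
parallel to $\partial K$ are wave fronts with common normal lines. Their
singular points sweep out the \emph{caustic}, across which the number of
normals through a point changes. We set
\[
 \N(K):=\sup_{x\in\R^n}\#\{p\in\partial K\,;\,
 \text{the normal line at $p$ contains $x$}\}.
\]
The \emph{concurrent normals conjecture} \cite[A3]{CFG} states that some
interior point of $K$ lies on at least $2n$ normals. It is elementary for
$n=2$. Heil \cite{H} proved it for $n=3$, and Pardon \cite{P} for $n=4$ and
$C^{1,1}$ boundary. It holds for centrally symmetric bodies by the
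Lusternik--Schnirelmann theorem, and every polytope has a point with $2n+2$
normals \cite{NPS}. Points with six normals are studied in \cite{M} and
\cite{GP}, and a symplectic formulation is given in \cite{DE}. The smallest
value of $\N(K)$ that we have found in the literature is $2n$, attained by
ellipsoids with distinct axes.

Behind the conjecture lies the question of whether the number of concurrent
normals must grow linearly with the dimension at all. We answer it in the
negative.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every
$n\ge2$ there are convex bodies $K\subset\R^n$ with $C^\infty$ boundary,
arbitrarily $C^\infty$-close to the unit ball, such that
\[
 \N(K)\le C\sqrt n .
\]
\end{theorem}

These bodies are not generic, and we do not compute $C$. A simpler version
of the construction gives a bound that is both explicit and stable.

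\begin{theorem}\label{thm:explicit}
For every $n\ge7$ there is a non-empty set of smooth, positively curved
convex bodies in $\R^n$, open in the $C^\infty$-topology of support
functions, on which
\[
 \N(K)\le 2n+28-2\left\lfloor\frac{n-1}{3}\right\rfloor .
\]
In particular, $\N(K)<2n$ on this set whenever $n\ge46$.
\end{theorem}

We do not decide the conjecture for $5\le n\le45$, and we do not know
whether $\sqrt n$ is the optimal order.

A related analysis of parallel fronts is given by Kokubu, Rossman,
Saji, Umehara and Yamada \cite{KRSUY}. They recognize a singular point by
comparing its null direction with the singular set, and they apply this
test to a whole parallel family at once. Transversality gives a cuspidal
edge, and simple tangency gives a swallowtail. If the null direction is
tangent along an entire singular curve, that curve collapses to a cone-like
point, as on their hourglass \cite[Proposition 1.3 and Sections 4--6]{KRSUY}.
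This last case, exceptional in their work, resembles our building block.
At a cone-like point a whole sphere of normals meets, and a small
perturbation turns that sphere into a concurrent normals problem of lower
dimension. If few such spheres meet at any one point, the count improves
under iteration.

To make this precise, fix integers $d\ge1$ and $J\ge3$, smooth functions
$h,g_1,\dots,g_J$ on the closed unit ball $B^d$, and real numbers
$\eps_1,\dots,\eps_J$. We call these \emph{data with $J$ blocks}. Given
positive integers $m_1,\dots,m_J$, put $n=(J+1)d+\sum m_j$ and write
\[
 u=(t,V_1,\dots,V_J)\in\R^n,\qquad t\in\R^d,\quad
 V_j=(w_j,v_j)\in\R^d\times\R^{m_j}.
\]
We consider the fronts whose support functions differ by constants from
\begin{equation}\label{eq:H}
 H(u)=h(t)+\sum_{j=1}^J\Bigl(\tfrac12g_j(t)|V_j|^2+\eps_j\inner{t}{w_j}\Bigr).
\end{equation}
Rotation of $v_j$ produces cone-like points, which fill the compact set
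\[
 D_j:=\{\nabla H(u)-g_j(t)u\,;\,|u|=1\}.
\]
The data are \emph{admissible} if no three of the $D_j$ meet and some
non-degeneracy conditions hold (Definition~\ref{def:adm}).

\begin{proposition}\label{prop:criterion}
Suppose that admissible data with $J$ blocks exist. Then there is a constant
$C$ such that, for every $n\ge2$, there are smooth convex bodies
$K\subset\R^n$ arbitrarily $C^\infty$-close to the unit ball with
$\N(K)\le Cn^{\log2/\log J}$.
\end{proposition}

This criterion is proved in Sections~\ref{sec:cone} and~\ref{sec:local}.
Section~\ref{sec:global} constructs admissible data with four blocks, and
Section~\ref{sec:example} gives explicit data with three.

Several standard devices are used. These are the description of normals by
support functions (see \cite{M}, \cite{DE}), reduction to a manifold of
critical points, the secular equation of an ellipsoid, and the counting of
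complex normals (cf.\ \cite{DHOST}). The sets $D_j$ are separated by the
familiar Morse-theoretic move of sliding a saddle along its level curve
until it leaves the domain.

\section{Cone-like singular points}\label{sec:cone}
\subsection{Preliminaries}
Let $H$ be any smooth function near $S^{n-1}$. The maps
\[
 f_R(u)=\nabla H(u)+\bigl(R+H(u)-\inner{\nabla H(u)}{u}\bigr)u
 \qquad(u\in S^{n-1},\ R\in\R)
\]
are parallel fronts with unit normal $u$. For large $R$, the front $f_R$
bounds a positively curved convex body $K_R$ with support function $R+H$,
and $K_R/R$ tends smoothly to the unit ball. The normals through $x$
correspond bijectively to the solutions $(u,\lambda)$ of
\begin{equation}\label{eq:normal}
 \nabla H(u)-\lambda u=x,\qquad |u|^2=1,
\end{equation}
that is, to the critical points of $H-\inner{x}{\cdot}$ on the sphere.
We write $\N(H)$ for $\N(K_R)$. If $|x|$ is large compared with the
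$C^2$-norm of $H$, there are exactly two solutions.

For analytic $H$ we also consider complex solutions, extending the inner
product bilinearly. The \emph{multiplicity} of a solution is the dimension
of its local algebra. It is finite exactly when the solution is isolated
among the complex solutions. A solution of multiplicity $r$ splits into at
most $r$ solutions under a small holomorphic perturbation, and into exactly
$r$ under a small generic change of $x$. We need the following smooth
counterpart, whose proof is recalled in the appendix.

\begin{lemma}\label{lem:mult}
Let $F$ be a real-analytic map from a neighborhood of $0\in\R^l$ to $\R^l$,
with a zero of finite multiplicity $r$ at $0$. If smooth maps $F_k$ converge
to $F$ in $C^\infty$, then for large $k$ they have at most $r$ zeros in a
fixed small neighborhood of $0$.
\end{lemma}

\subsection{Admissible data}
Let $H$ be as in \eqref{eq:H}, and write $x=(x_0,x_1,\dots,x_J)$ with
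$x_j=(x_j',x_j'')\in\R^d\times\R^{m_j}$. Then \eqref{eq:normal} becomes
\begin{align}
 (g_j(t)-\lambda)V_j+\eps_j(t,0)&=x_j\qquad(1\le j\le J),\label{eq:V}\\
 \nabla h+\sum_j\bigl(\tfrac12|V_j|^2\nabla g_j+\eps_jw_j\bigr)-\lambda t
   &=x_0,\label{eq:t}\\
 |t|^2+\sum_j|V_j|^2&=1.\label{eq:S}
\end{align}
A solution has \emph{type $j$} if $\lambda=g_j(t)$, and is \emph{ordinary}
if it has no type. Thus $x\in D_j$ if and only if there is a real solution
of type $j$, and in that case $x_j''=0$. On the hypersurface
$\lambda=g_j(t)$, the infinitesimal rotations of $v_j$ are null directions
of $(u,\lambda)\mapsto\nabla H-\lambda u$, and they are tangent to the
hypersurface. This is the situation of the hourglass.

The system with $m_1=\dots=m_J=1$ is called the \emph{reduced system}.

\begin{definition}\label{def:adm}
The data are \emph{admissible with constant $C_0$} if $h$ and the $g_j$ are
real-analytic near $B^d$, all $\eps_j$ are non-zero, and the following hold
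for the reduced system.
\begin{enumerate}
\item[(A1)] $g_1<\dots<g_J$ on $B^d$.
\item[(A2)] No point belongs to three of the sets $D_j$.
\item[(A3)] For every real $x$, the multiplicities of the real solutions
are finite and have sum at most $C_0$.
\end{enumerate}
\end{definition}

By compactness of the sphere, (A1) and (A2) persist under $C^1$-small changes
of $h,g_j$ and small changes of $\eps_j$. This applies to arbitrary smooth
data, including data with $\eps_j=0$.

When working near solutions of type $j$, we abbreviate
\[
 v=v_j,\qquad s=|v|^2,\qquad \mu=g_j(t)-\lambda,\qquad
 z=\bigl(t,w_j,(V_i)_{i\ne j}\bigr),
\]
and use $\mu$ as an unknown in place of $\lambda$. Part of \eqref{eq:V}
reads $\mu v=x_j''$. We call all the other equations the \emph{remaining
equations}. They contain $v$ only through $s$, which we treat in them as an
independent unknown.

\begin{lemma}\label{lem:structure}
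Fix admissible data, arbitrary $m_j$, and $x\in\R^n$. The real solutions
consist of finitely many ordinary ones and, for each of the at most two
indices $j$ with $x\in D_j$, a set $\Sigma_j$ with these properties.
\begin{enumerate}
\item $\Sigma_j$ is a single orbit of $O(m_j)$, possibly a point.
\item On $\Sigma_j$, the Jacobian of the remaining equations with respect
to $(z,s)$ is invertible.
\item The function $s=\sigma(\mu)$ defined by the remaining equations
vanishes at $0$ to a finite order $\nu_j\ge0$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:budget}
 \sum_{\text{\rm ordinary real solutions}}(\text{\rm multiplicity})
 +\sum_{j:\,x\in D_j}(2+\nu_j)\le C_0 .
\end{equation}
\end{lemma}

\begin{proof}
At $\mu=0$ the remaining equations can be solved in order. The equation
$\mu w_j+\eps_jt=x_j'$ gives $t$. By (A1), \eqref{eq:V} then gives $V_i$ for
$i\ne j$. Next, \eqref{eq:S} gives $|V_j|^2=|w_j|^2+s$, and \eqref{eq:t}
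gives $w_j$. Each step is linear in the new unknown with invertible
coefficient. This proves (1) and (2).

Rotate each $x_i''$ onto the first coordinate axis of $\R^{m_i}$. Then every
ordinary solution, and some point of each $\Sigma_j$, solves the reduced
system. So (A2) holds for all $m_j$. At an ordinary solution, the additional
equations set the additional coordinates, multiplied by units, equal to
zero. Its multiplicity is therefore the same as in the reduced system.

Near type $j$ the reduced system is equivalent to $\mu v=0$,
$v^2=\sigma(\mu)$, with $v$ a scalar. By (A3), $\sigma\not\equiv0$. If
$\sigma(0)>0$, there are two simple solutions and $\nu_j=0$. If
$\sigma(0)=0$, there is one solution, of multiplicity $2+\nu_j$. Now
\eqref{eq:budget} follows from (A3).
\end{proof}

\section{Local properties of the perturbed fronts}\label{sec:local}
Throughout this section, $H$ is given by \eqref{eq:H} for admissible data
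with constant $C_0$.

\subsection{Quadratic perturbations}
Put $Q(v)=\frac12\sum_{i=1}^m i\,(v^i)^2$ for $v=(v^1,\dots,v^m)\in\R^m$.
For $\delta\ne0$ and a holomorphic function $\sigma$, consider the complex
system
\begin{equation}\label{eq:secular}
 (\mu+\delta i)v^i=\xi^i\quad(1\le i\le m),\qquad |v|^2=\sigma(\mu).
\end{equation}
The number of its solutions with $\mu$ in a given disc is at most the number
of zeros there, counted with multiplicity, of
\[
 \Delta(\mu)=\prod_i(\mu+\delta i)^2\cdot
 \Bigl(\sigma(\mu)-\sum_i\frac{(\xi^i)^2}{(\mu+\delta i)^2}\Bigr).
\]
Indeed, if $\mu\ne-\delta i$ for all $i$, then $\mu$ determines $v$ and
$\Delta(\mu)=0$. If $\mu=-\delta i$, then $\xi^i=0$, there are at most two
solutions, and $\Delta$ has at least a double zero. Taking $\delta=1$ and
$\sigma\equiv1$, we see that for the function $Q$ the multiplicities in
\eqref{eq:normal} have sum at most $2m$.

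\begin{proposition}\label{prop:quadratic}
For small $\delta>0$, every function $\widetilde H$ sufficiently
$C^\infty$-close to $H+\delta\sum_jQ(v_j)$ satisfies
\[
 \N(\widetilde H)\le N:=C_0+\max_{i\ne j}\,(2m_i+2m_j-4).
\]
\end{proposition}

\begin{proof}
Fix a real point $x^*$. Let $\delta>0$ be small and let $x$ be a complex
point near $x^*$. Near an ordinary solution for $(H,x^*)$, the number of
perturbed solutions is bounded by its multiplicity.

Near $\Sigma_j$, Lemma~\ref{lem:structure} and the holomorphic implicit
function theorem reduce the perturbed system to \eqref{eq:secular}. Here
$\xi=x_j''$, and $\sigma$ depends holomorphically on $(\delta,x)$. At
$(\delta,x)=(0,x^*)$ we have $\Delta=\mu^{2m_j}\sigma(\mu)$. By Rouch\'e's
theorem there are at most $2m_j+\nu_j$ solutions in a fixed complex
neighborhood of $\Sigma_j$.

By \eqref{eq:budget}, a fixed complex neighborhood of the real solution set
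for $(H,x^*)$ contains at most $N$ perturbed solutions. For real $x$ near
$x^*$ it contains all the real ones, so their multiplicities have sum at
most $N$. Only a bounded set of $x$ matters. By compactness, one small
$\delta$ works for all of them. Lemma~\ref{lem:mult}, applied to sequences
$\widetilde H_k\to H+\delta\sum Q(v_j)$ and convergent sequences of points
$x$, gives the assertion.
\end{proof}

\subsection{Flat perturbations}
To iterate, we replace $Q$ by a function that already has few normals. The
resulting count need not survive arbitrary perturbations, but it will
survive the following restricted ones.

\begin{definition}\label{def:tame}
Let $m\ge2$. A function $\psi\in C^\infty(S^{m-1})$ is \emph{$N$-tame} if
the following holds. Let $\ell_k=\inner{e_k}{\cdot}$ with $|e_k|=1$. Let
$A_k,B_k$ be smooth functions on a neighborhood of
$\psi(S^{m-1})\times[-1,1]$, converging in $C^\infty$ to constants
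$(A,B)\ne(0,0)$. Then for all large $k$ the $1$-form
\begin{equation}\label{eq:form}
 A_k(\psi,\ell_k)\,d\psi-B_k(\psi,\ell_k)\,d\ell_k
\end{equation}
has at most $N$ zeros on $S^{m-1}$.
\end{definition}

Constant sequences show that $\N(\psi)\le N$ for such $\psi$. In verifying
tameness we may pass to subsequences, so we may assume $e_k\to e$. If $A=0$,
then \eqref{eq:form} eventually has exactly two zeros. If $A\ne0$, its zeros
are the solutions of
\begin{equation}\label{eq:kappa}
 \nabla\psi(u)-\lambda u=\kappa_k\bigl(\psi(u),\ell_k(u)\bigr)e_k,
 \qquad |u|^2=1,
\end{equation}
where $\kappa_k=B_k/A_k\to\kappa:=B/A$. In particular, $Q$ is $2m$-tame by
Lemma~\ref{lem:mult}.

For $\psi\in C^\infty(S^{m-1})$, the function
\[
 \phi_\psi(v)=e^{-1/|v|^2}\psi(v/|v|),\qquad \phi_\psi(0)=0,
\]
is smooth on $\R^m$ and vanishes to infinite order at $0$.

\begin{proposition}\label{prop:step}
Suppose that $0\notin\bigcup_jD_j$, and let $\psi_j$ be $N$-tame on
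$S^{m_j-1}$ for each $j$. Then for all small $\delta>0$ the function
$H_\delta=H+\delta\sum_j\phi_{\psi_j}(v_j)$ is $(2N+C_0)$-tame.
\end{proposition}

The main point is a local count that remains valid when a sphere of normals
shrinks to a single normal.

\begin{lemma}\label{lem:local}
Let $\psi$ be $N$-tame on $S^{m-1}$ and put $\phi=\phi_\psi$. Let
$0<\delta_k\to0$, and let $\xi_k\to0$ in $\R^m$. Let $L_k(\mu,p,q)$ and
$\sigma_k(\mu,p,q)$ be smooth near $0\in\R^3$. Suppose that they converge in
$C^\infty$ to a constant $\kappa\ne0$ and to an analytic function
$\sigma(\mu)$, respectively, where $\sigma(0)\ge0$ and $\sigma$ has finite
order $\nu$ at $0$. Let $Z_k$ be sets of solutions $(\mu,v)$ of
\begin{equation}\label{eq:local}
\begin{gathered}
 \mu v+\delta_k\nabla\phi(v)=L_k(\mu,p,q)\,\xi_k,\qquad
 |v|^2=\sigma_k(\mu,p,q),\\
 p=\delta_k\phi(v),\qquad q=\inner{\xi_k}{v},
\end{gathered}
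\end{equation}
on which $\mu\to0$ and $|v|^2\to\sigma(0)$ uniformly as $k\to\infty$. Then
$\#Z_k\le N+2+\nu$ for large $k$.
\end{lemma}

We prove the lemma in Section~\ref{sec:lemma}, after drawing its
consequences.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Suppose that the assertion fails along a sequence $\delta_k\to0$. Scale each
limit pair in Definition~\ref{def:tame} to have norm one, and take a diagonal
subsequence. We obtain $e_k\to e$ and $(A_k,B_k)\to(A,B)\ne(0,0)$ such that
\eqref{eq:form}, with $\psi=H_{\delta_k}$, has more than $2N+C_0$ zeros for
every $k$. As above, $A\ne0$.

The systems \eqref{eq:kappa} converge in $C^\infty$ to \eqref{eq:normal} for
$H$ and $x=\kappa e$. Their solutions are bounded, so they accumulate only
on the set described in Lemma~\ref{lem:structure}. Near an ordinary
solution, their number is at most its multiplicity by Lemma~\ref{lem:mult}.

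Now suppose $x\in D_j$. Then $x\ne0$, so $\kappa\ne0$. Since $x_j''=0$, the
$v_j$-component $\xi_k$ of $e_k$ tends to $0$. In the perturbed remaining
equations, $v=v_j$ occurs only through
\[
 s=|v|^2,\qquad p=\delta_k\phi_{\psi_j}(v),\qquad q=\inner{\xi_k}{v}.
\]
Treat these as independent variables. The equations then converge in
$C^\infty$ to the unperturbed remaining equations, which do not involve
$p$ or $q$. By Lemma~\ref{lem:structure}~(2), they can be solved for $(z,s)$
in terms of $(\mu,p,q)$ on a neighborhood independent of $k$. Substitution
in the $v$-equation gives a system of the form \eqref{eq:local}. Hence at
most $N+2+\nu_j$ solutions lie near $\Sigma_j$.

There are at most two such indices $j$. By \eqref{eq:budget}, the total is
at most $2N+C_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Adding a linear function to $h$ translates all the $D_j$ and preserves
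admissibility. So we may assume $0\notin\bigcup D_j$, a condition
independent of the $m_j$. Let $N(n)\le2n$ be the least $N$ for which
$S^{n-1}$ carries an $N$-tame function. If $n\ge(J+1)d+2J$, we can choose
$m_j$ with sum $n-(J+1)d$ and $2\le m_j\le n/J$.
Proposition~\ref{prop:step} gives
\[
 N(n)+C_0\le2\max_j\bigl(N(m_j)+C_0\bigr).
\]
Choose $C$ so that $N(n)+C_0\le Cn^{\log2/\log J}$ for the finitely many
smaller $n\ge2$. The same inequality follows for all $n$ by induction.
The bodies $K_R/R$ have the required properties.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}\label{sec:lemma}
We may pass to subsequences freely. Put $a_k=|\xi_k|$ and $s=|v|^2$. We
divide $Z_k$ into two parts. All estimates are uniform on the part under
consideration.

\medskip\noindent\emph{Case 1: at most $N$ solutions have $s^4>a_k$.}
We may assume that such solutions exist for each $k$. Write
$v=\sqrt s\,\omega$ with $|\omega|=1$, and $\xi_k=a_ke_k$ with $|e_k|=1$.
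Put $\ell_k=\inner{e_k}{\cdot}$. The radial and tangential parts of the first
equation in \eqref{eq:local} are
\begin{equation}\label{eq:polar}
 \mu=\frac{L_kq}{s}-\frac{2p}{s^2},\qquad
 \delta_ke^{-1/s}\,d\psi=L_ka_k\sqrt s\,d\ell_k\quad\text{at }\omega .
\end{equation}
We have $p=o(s^4)$ because $\delta_k\to0$. Also $|q|\le a_k\sqrt s=o(s^4)$.
This follows from $a_k\to0$ if $\sigma(0)>0$, and from $a_k<s^4$ and $s\to0$
if $\sigma(0)=0$. Hence $\mu=o(s^2)$. With $s_k:=\sigma_k(0,0,0)$, the second
equation in \eqref{eq:local} gives $s=s_k+o(s^2)$. Thus $s_k>0$, and
\[
 s=s_k+s_k^2S,\qquad \mu=s_k^2M,\qquad\text{where } S,M\to0 .
\]
Moreover, $b_k:=\delta_ke^{-1/s_k}>0$ and $c_k:=a_k\sqrt{s_k}$ are both
$o(s_k^4)$. Writing $\alpha=\psi(\omega)$ and $\beta=\ell_k(\omega)$, we have
\[
 p=b_k\,\alpha\,e^{S/(1+s_kS)},\qquad q=c_k\,\beta\sqrt{1+s_kS}.
\]

Regard $\alpha,\beta$ as independent variables in a large bounded set. The
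two scalar equations become
\[
 M=s_k^{-2}\Bigl(\frac{L_kq}{s}-\frac{2p}{s^2}\Bigr),\qquad
 S=s_k^{-2}\bigl(\sigma_k(s_k^2M,p,q)-\sigma_k(0,0,0)\bigr).
\]
For $(S,M)$ in a fixed small neighborhood of $0$, the functions $p/s_k^4$
and $q/s_k^4$ tend to zero in $C^\infty$. So the right-hand sides converge
in $C^\infty$ to $0$ and to $M\int_0^1\sigma'(r\sigma(0)^2M)\,dr$,
respectively. The limit system has the unique solution $S=M=0$, and it is
non-degenerate. For large $k$, the equations therefore determine $(S,M)$ as
smooth functions of $(\alpha,\beta)$, tending to zero in $C^\infty$.

Substitute these functions in the tangential equation of \eqref{eq:polar}
and divide by $b_k+c_k$. We get a form \eqref{eq:form} with
\[
 A_k=\frac{b_k}{b_k+c_k}\,e^{S/(1+s_kS)},\qquad
 B_k=\frac{c_k}{b_k+c_k}\,L_k\sqrt{1+s_kS}.
\]
Along a subsequence, $(A_k,B_k)\to(\tau,\kappa(1-\tau))\ne(0,0)$ in
$C^\infty$ for some $\tau\in[0,1]$. By tameness there are at most $N$
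possible $\omega$, and each determines $(\mu,v)$.

\medskip\noindent\emph{Case 2: at most $2+\nu$ solutions have $s^4\le a_k$.}
For large $k$ these occur only if $\sigma(0)=0$. If $a_k=0$, then $v=0$ and
$\sigma_k(\mu,0,0)=0$, so Rolle's theorem gives at most $\nu$ solutions.
Assume now that $a_k>0$.

Call a sequence of functions \emph{negligible} if each of its $C^r$-norms is
$O(a_k^l)$ for every $l$. Let $\theta$ be a compactly supported smooth
function equal to $1$ near the closed unit ball. Since $\phi$ is flat at $0$,
\[
 \phi_k(v):=\delta_k\phi(v)\,\theta(a_k^{-1/8}v)
\]
is negligible. It agrees with $\delta_k\phi$ near the solutions in question.
At these solutions $|\mu||v|\ge|\kappa|a_k/2$ and $|v|\to0$, so
$|\mu|\ge a_k$ for large $k$.

Choose orthonormal coordinates $v=(y,v')$ in which $\xi_k=(a_k,0)$. For
$|\mu|\ge a_k/2$, the equation $v'=-\mu^{-1}\nabla_{v'}\phi_k(y,v')$ has a
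unique solution $v'=v_k'(\mu,y)$, by the contraction principle. Implicit
differentiation shows that $v_k'$ is negligible, since each derivative costs
only a fixed power of $a_k^{-1}$. Multiply $v_k'$ by a fixed smooth function
of $\mu/a_k$ that vanishes for $|\mu|\le 2a_k/3$ and equals $1$ for
$|\mu|\ge a_k$. The product is defined for all $\mu$ and is still negligible.

After substituting it for $v'$, our solutions give distinct zeros of
\[
 (\mu,y)\longmapsto
 \bigl(\mu y+\partial_y\phi_k-a_kL_k(\mu,\phi_k,a_ky),\;
 y^2+|v'|^2-\sigma_k(\mu,\phi_k,a_ky)\bigr).
\]
These maps converge in $C^\infty$ to $(\mu y,\,y^2-\sigma(\mu))$, whose zero
at the origin has multiplicity $2+\nu$. Lemma~\ref{lem:mult} completes the
proof.\qed

\section{Global properties of the caustic}\label{sec:global}
We now construct admissible data with $d=2$ and $J=4$. The blocks form two
close pairs, and cone-like points from different pairs can coincide only
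near $x=0$. There we separate the two members of each pair.

\subsection{Preliminaries}
The following lemma describes one pair after rescaling.

\begin{lemma}\label{lem:strip}
There are smooth functions $A,G_1,G_2$ of $(a,y)\in\R\times[-1,1]$, bounded
together with all their derivatives, with the following properties.
\begin{enumerate}
\item $A=0$ for $|y|\le3/4$, and $G_2-G_1\ge1/2$.
\item For $F_j=\frac12a^2+A+\frac12(1-y^2)G_j$, the two sets
\[
 I_j=\{\partial_yF_j(a,y)\,;\,\partial_aF_j(a,y)=0\}\qquad(j=1,2)
\]
are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $(r,y)$ with $r=a-y$. This does not change the $I_j$.
Choose smooth functions in the following order.
\begin{itemize}
\item $\theta(r)\in[0,1]$ equals $1$ on $[-\frac14,\frac14]$ and is supported
in $(-\frac12,\frac12)$.
\item $b(y)\in[0,5]$ equals $5$ near $\pm1$. Its support lies in $|y|>3/4$,
so close to $\pm1$ that $(1-y^2)b\max|\theta'|<1/4$.
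\item $\chi(y)$ equals $1$ near $\pm1$, and $b\equiv5$ near its support.
\item $\zeta(r)$ is supported in $(-\frac14,\frac14)$ and has $\zeta'(0)=2$.
It is so small in $C^0$ that $|\zeta\chi'|\le1$ and
$|\zeta(1-\chi)/(1-y^2)|\le1/4$.
\end{itemize}
Set
\[
 A=-\zeta\chi,\qquad G_1=-2\theta b,\qquad
 G_2=1-2\zeta\,\frac{1-\chi}{1-y^2}.
\]
Then (1) holds, and
\[
 F_1=\tfrac12(r+y)^2-\zeta\chi-(1-y^2)\theta b,\qquad
 F_2=\tfrac12r^2+ry+\tfrac12-\zeta .
\]
If $\partial_rF_2=r+y-\zeta'(r)$ vanishes, then $0<|r|\le1$. Since
$\partial_yF_2=r$, we get $I_2\subset[-1,1]\setminus\{0\}$.

Suppose that $\partial_rF_1=0$. If $|r|\ge1/2$ or $|y|\le3/4$, then
$\partial_yF_1=\partial_rF_1=0$. Otherwise $|r+y|>1/4$, which forces
$\zeta'\chi\ne0$. Then $\theta=1$ and $b=5$ near the point, so
$|\partial_yF_1|=|r+11y-\zeta\chi'|\ge7$. This proves (2).
\end{proof}

For small $\rho>0$ and $t=(t_1,t_2)\in B^2$, define
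\begin{equation}\label{eq:four}
\begin{gathered}
 h=\tfrac12t_1^2+\rho^2A(t_1/\rho,t_2)-\rho^2A(t_2/\rho,t_1),\\
 g_j=\rho^2G_j(t_1/\rho,t_2),\qquad
 g_{5-j}=1-\rho^2G_j(t_2/\rho,t_1)\qquad(j=1,2).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:four}
For small $\rho$, the data \eqref{eq:four} with all $\eps_j=0$ satisfy
{\rm(A1)} and {\rm(A2)}.
\end{lemma}

\begin{proof}
Condition (A1) follows from Lemma~\ref{lem:strip}~(1). Suppose that (A2)
fails along a sequence $\rho\to0$. Exchanging $t_1$ with $t_2$ and $V_j$ with
$V_{5-j}$ turns $H$ into $\frac12|u|^2-H$, and exchanges the types $j$ and
$5-j$. So we may assume that some $x$ has solutions of types $1$, $2$ and
$l$, where $l\in\{3,4\}$. Then $x_1=x_2=0$. Write $x_0=(X,Y)$.

At the solution of type $l$ we have $\lambda=1+O(\rho^2)$ and $V_1=V_2=0$.
Thus \eqref{eq:V} gives $x_3,x_4=O(\rho^2)$, and \eqref{eq:t} gives
\[
 X=\rho\,\partial_aA(t_1/\rho,t_2)+O(\rho^2),\qquad Y=-t_2+O(\rho).
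\]
At the solutions of types $1$ and $2$ we have $\lambda=O(\rho^2)$, whence
\[
 X=t_1+O(\rho),\qquad Y=O(\rho).
\]
It follows that $t_2=O(\rho)$ at the solution of type $l$. There
$\partial_aA$ vanishes, so $X=O(\rho^2)$. Consequently $t_1=O(\rho)$ at the
solutions of types $1$ and $2$.

At the solution of type $j\in\{1,2\}$, put $(a_j,y_j)=(t_1/\rho,t_2)$. These
points stay bounded, and the last term of $h$ vanishes near $t$. By
\eqref{eq:V}, $V_{3-j}=0$ and $V_3,V_4=O(\rho^2)$. Therefore
$|V_j|^2=1-y_j^2+O(\rho^2)$. Since $\lambda=\rho^2G_j(a_j,y_j)$, equation
\eqref{eq:t} becomes
\[
 X/\rho=\partial_aF_j(a_j,y_j)+O(\rho^2),\qquad
 Y/\rho^2=\partial_yF_j(a_j,y_j)+O(\rho^2).
\]
Here $X/\rho\to0$. A limit along a subsequence gives a common point of $I_1$
and $I_2$, contrary to Lemma~\ref{lem:strip}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It remains to arrange (A3). The next lemma is also used in
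Section~\ref{sec:example}.

\begin{lemma}\label{lem:curve}
Suppose that $h$ and the $g_j$ are rational functions, regular on $B^d$, that
{\rm(A1)} holds, and that all $\eps_j\ne0$. If a real solution of the reduced
system has infinite multiplicity, then it lies on an irreducible complex
curve of solutions along which $t$ is non-constant.
\end{lemma}

\begin{proof}
The solution lies on an irreducible curve of solutions. So it suffices to
show that, for real $x$ and fixed $t\in B^d$, there are finitely many complex
solutions. There are at most two of each type, by the proof of
Lemma~\ref{lem:structure}. An ordinary solution is determined by $\lambda$,
which satisfies
\begin{equation}\label{eq:Gamma}
 \sum_j\frac{P_j(t)}{(\lambda-g_j(t))^2}=1-|t|^2,\qquad
 P_j(t):=|x_j-\eps_j(t,0)|^2 .
\end{equation}
This equation has finitely many roots unless $|t|=1$ and all $P_j(t)=0$. In
that case all $V_j$ vanish, because $x$ and $t$ are real, and \eqref{eq:t}
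determines $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Approximate the functions of Lemma~\ref{lem:four} in $C^1$ by polynomials,
and take all $\eps_j$ small and non-zero. Then (A1) and (A2) still hold. Fix
these $g_j$ and $\eps_j$. We let $h$ vary in the space $\mathcal P$ of complex
polynomials of degree at most $D$. Here $D$ is so large that $\mathcal P$
contains the chosen $h$, and that $1$-jets at any $16$ distinct points can be
prescribed.

The reduced system has $x\in\C^{14}$. Let $W_x$ be the set of complex
solutions of \eqref{eq:V} and \eqref{eq:S} at which the $g_j(t)$ are distinct.
It does not depend on $h$, and $\dim W_x\le2$. Indeed, its ordinary points
are determined by the solutions $(t,\lambda)\in\C^3$ of the non-trivial
equation \eqref{eq:Gamma}. At its points of type $j$, everything is fixed
except $V_j$, which lies on a quadric in $\C^3$.

Consider the tuples $(h,x,p_1,\dots,p_{16})$ in which the points $p_i\in W_x$
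have distinct $t$-coordinates, satisfy \eqref{eq:t}, and give the same value
to $H-\inner{x}{u}$. For fixed $(x,p_1,\dots,p_{16})$, these are $32+15$
independent affine conditions on $h$. So the tuples form a constructible set
of dimension at most
\[
 14+32+\dim\mathcal P-47<\dim\mathcal P .
\]
Hence we can choose a real $h$, close enough to the original one to retain
(A2), that occurs in no such tuple.

The function $H-\inner{x}{u}$ is constant on every irreducible curve of
solutions, since these are its critical points on the complex sphere. By
Lemma~\ref{lem:curve} and the choice of $h$, all real solutions have finite
multiplicity. B\'ezout's theorem bounds the sum of the multiplicities
independently of $x$. Thus the data are admissible, and
Proposition~\ref{prop:criterion} with $J=4$ proves the theorem.
\end{proof}

\section{An explicit example}\label{sec:example}
Take $d=1$, $J=3$, $h=0$ and
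\begin{equation}\label{eq:three}
 (g_1,g_2,g_3)=(-1,\,-3\zeta,\,1),\qquad
 \zeta(t)=\frac{\eta^2t}{\eta^2+t^2},\qquad
 (\eps_1,\eps_2,\eps_3)=(\eps,1,\eps).
\end{equation}
Here $\eta>0$ is small, and $\eps>0$ is small in terms of $\eta$. We have
\begin{equation}\label{eq:zeta}
 -\tfrac18\le\zeta'\le1,\qquad |\zeta|,\,|t\zeta'|\le\eta/2,\qquad
 |t\zeta|,\,|t^2\zeta'|\le\eta^2 .
\end{equation}
In particular, (A1) holds.

\begin{lemma}\label{lem:three}
The data \eqref{eq:three} satisfy {\rm(A2)}.
\end{lemma}

\begin{proof}
By openness we may take $\eps=0$. Suppose that $x$ has solutions of all three
types. Then $x_1=x_3=0$ and $x_2=(Y,0)$, where $Y\in[-1,1]$ is the
$t$-coordinate of the solution of type $2$.

At a solution with $\lambda=\pm1$ we have $V_2=(w_2,0)$ and
$(g_2-\lambda)w_2=Y-t$. By \eqref{eq:t} and \eqref{eq:zeta},
\[
 x_0=-\lambda Y+\lambda g_2w_2-\tfrac32\zeta'(t)w_2^2
    =-\lambda Y-\tfrac32\zeta'(t)Y^2+O(\eta|Y|+\eta^2).
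\]
Subtracting the equations for the two signs gives
$2|Y|\le\frac{27}{16}|Y|+O(\eta|Y|+\eta^2)$. Hence $Y$ and $x_0$ are
$O(\eta^2)$. At the solution of type $2$, however, $V_1=V_3=0$ and
\[
 x_0=w_2-\tfrac32\zeta'(Y)(1-Y^2)+3Y\zeta(Y)\le-\tfrac12+O(\eta^2).
\]
This is impossible for small $\eta$.
\end{proof}

\begin{lemma}\label{lem:38}
The data \eqref{eq:three} satisfy {\rm(A3)} with $C_0=38$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:Gamma} defines a curve $\Gamma$ of degree six over the
$t$-line. On it, \eqref{eq:V} expresses the $V_j$ as rational functions.
The ordinary solutions are the points at which
\[
 \Xi:=\sum_j\eps_jw_j+\tfrac12g_2'\,|V_2|^2-\lambda t
\]
equals $x_0$.

Let $x$ be arbitrary, and consider a branch of $\Gamma$ over $t=\infty$. Put
\[
 T(\lambda)=-\lambda+\frac{\eps^2}{\lambda+1}+\frac1\lambda
            +\frac{\eps^2}{\lambda-1}.
\]
Dividing \eqref{eq:Gamma} by $t^2$ shows that $\lambda$ tends to a finite
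value $\lambda_0\notin\{0,\pm1\}$ with $T'(\lambda_0)=0$. Moreover,
$\Xi/t\to T(\lambda_0)$. The numerator of $T$ has degree four, and $T$ has
four distinct real zeros. So $T(\lambda_0)\ne0$, and $\Xi$ has a pole of the
same order as $t$.

A curve of solutions with non-constant $t$ is ordinary at its generic point,
since type $j$ forces $\eps_jt=x_j'$. It would therefore give a branch over
$t=\infty$ on which $\Xi$ is constant, which we have just excluded. By
Lemma~\ref{lem:curve}, all real solutions have finite multiplicity.

It now suffices to bound the number of complex solutions for generic $x$.
These are all ordinary, so their number is at most the total order of the
poles of $\Xi$ on the compactified normalization of $\Gamma$. We may assume
that $\sum P_j(\pm1)\ne0$, and that the zeros of each $P_j$ are simple and
avoid the points where $g_2\in\{1,-1,\infty\}$. A pole can occur only in the
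following places.
\begin{enumerate}
\item Over $t=\infty$. The total order is at most $6$, by the above.
\item Over $t=\pm\sqrt{-1}\,\eta$, where $g_2$ has a simple pole. Four roots
$\lambda$ remain bounded and away from $\pm1$. For these, $V_2=O(1/g_2)$ and
$\Xi$ is bounded. On the other two branches,
$(\lambda-g_2)^2\to P_2/(1-t^2)\ne0$, and $\Xi$ has at most a double pole.
The total is at most $8$.
\item Where $t$ and $g_2$ are finite and $\lambda=\infty$. Then $t=\pm1$ and
$\lambda^2(1-t^2)\to\sum P_j\ne0$. Each sign gives one simple pole, for a
total of $2$.
\item Where $t$, $\lambda$ and $g_2$ are finite and $\lambda=g_j$ for exactly
one $j$. By \eqref{eq:S}, $|V_j|^2$ is the restriction of a function
holomorphic in $(t,\lambda)$. The curve has the local equation
$P_j(t)=(\lambda-g_j)^2|V_j|^2$. So $P_j(t)=0$, the function $\lambda-g_j$ is
a local parameter, and $\Xi$ has at most a simple pole. The total is at
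most $6$.
\item Where $\lambda=g_2=g_j$ with $j\in\{1,3\}$. There are four such points.
At each, $\Gamma$ has a node with tangent cone
$P_j(\lambda-g_2)^2+P_2(\lambda-g_j)^2=0$. On either branch the $V_i$ have at
most simple poles, and $\Xi$ has at most a double pole. The total is at
most $16$.
\end{enumerate}
The sum is $6+8+2+6+16=38$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Choose $m_1,m_2,m_3\ge1$ with $\sum(m_j+1)=n-1$ and
$m_j+1\ge\lfloor(n-1)/3\rfloor$. By Lemmas~\ref{lem:three} and~\ref{lem:38},
Proposition~\ref{prop:quadratic} applies. For small $\delta>0$ and large $R$,
it covers all support functions close to
\[
 R+\frac{|V_3|^2-|V_1|^2}{2}-\frac{3\eta^2t\,|V_2|^2}{2(\eta^2+t^2)}
 +t(\eps w_1+w_2+\eps w_3)+\delta\sum_{j=1}^3Q(v_j).
\]
For the corresponding bodies,
\[
 \N(K)\le34+2\max_{i\ne j}(m_i+m_j)=2n+28-2\min_j(m_j+1).\qedhere
\]
\end{proof}

\appendix
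\section{Proof of Lemma~\ref{lem:mult}}
We use a standard consequence of the Malgrange preparation theorem.

\begin{fact}[{\cite[Chapter VII, Section 2]{GG}}]\label{fact:GG}
Let $G\colon(\R^l,0)\to(\R^l,0)$ be a smooth map whose local algebra has
finite dimension $r$. Then there is a neighborhood $U$ of $0$ such that every
point sufficiently close to $0$ has at most $r$ preimages in $U$.
\end{fact}

Take a closed ball about $0$ in which $F$ has no other zero. The zeros of
$F_k$ in this ball tend to $0$. If the lemma fails, we can pass to a
subsequence in which each $F_k$ has more than $r$ such zeros and
$\|F_k-F\|_{C^k}\le2^{-k^2}$. Let $\beta$ be a smooth function supported in
$(3/4,3/2)$ with $\beta(1)=1$. The map
\[
 G(z,s)=\Bigl(F(z)+\sum_k\beta(2^ks)\bigl(F_k(z)-F(z)\bigr),\;s\Bigr)
\]
is smooth and has the same local algebra as $F$. The points $(0,2^{-k})$ have
more than $r$ preimages, all tending to the origin. This contradicts
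Fact~\ref{fact:GG}.\qed

\end{document}
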